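\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Arbitrary blow-up sets and rates]{Arbitrary blow-up sets and blow-up rates for the harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the blow-up set of the harmonic map flow can be any nonempty compact subset of a subtorus of codimension two, with the gradient growing faster than any prescribed function. For type~I singularities it can be any nonempty compact subset of a subtorus of codimension three. All these singularities develop from smooth data on a flat torus. They occur in one fixed target, an arbitrarily small smooth perturbation of the product of a round sphere and a flat space.
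\end{abstract}
\maketitle

The subject of this note is the first singular time of the harmonic map flow
\begin{equation}\label{flow}
 U_t=\tau(U)\,,
\end{equation}
where $U$ maps the flat torus $\T^d=(\R/2\pi\mathbb{Z})^d$ to a Riemannian manifold $(N,h)$ and $\tau$ is the tension field. If the target is the unit sphere, the equation reads
\begin{equation}\label{sphere}
 u_t=\Delta u+|\nabla u|^2u\,.
\end{equation}
Suppose that $U$ is smooth for $0\le t<1$. Its blow-up set consists of the points $x$ such that $|\nabla U|$ is unbounded in every neighborhood of $(1,x)$. The blow-up is of type~I if $(1-t)|\nabla U|^2$ is bounded, and of type~II otherwise. We ask which sets and which rates can occur.

The standard models are equivariant. Let $2\le m\le d$, write $x=(y,z)$ with $y\in\R^m$ and $r=|y|$, and put
\begin{equation}\label{ansatz}
 u=\Big(\frac{y}{r}\sin v,\ \cos v\Big)\in S^m\subset S^d\,,\qquad v=v(t,r,z)\,.
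\end{equation}
Then Eq.\eqref{sphere} becomes
\begin{equation}\label{eqv}
 v_t=v_{rr}+\frac{m-1}{r}\,v_r+\Delta_z v-\frac{m-1}{2r^2}\sin 2v\,.
\end{equation}
Type~I blow-up is modeled on shrinkers $v=f(r/\sqrt{1-t})$. Fan \cite{fan} proved that for $3\le m\le 6$ there are smooth shrinkers with $f(0)=0$, $f'(0)>0$ and $f(\infty)$ finite; we fix one for each such $m$. Bizo\'n and Wasserman \cite{bw} proved that there are none for $m\ge7$.

Type~II blow-up is modeled on the static solutions $v=Q(r/\lambda)$, where $Q(0)=0$ and $Q'(0)=1$. For $m=2$ we have $Q(\rho)=2\arctan(\rho/2)$. For $m\ge3$ the equation for $Q$ is a damped pendulum in the variable $\log\rho$. Its solution tends to the equator $\pi/2$, where the characteristic exponents solve $\nu^2+(m-2)\nu+m-1=0$ and have real parts at most $-1/2$. Hence, for all $m\geq2$ and $k\ge0$,
\begin{equation}\label{Qtail}
 (\rho\partial_\rho)^k\big(Q(\rho)-Q(\infty)\big)=O(\rho^{-1/3})\qquad\text{as }\rho\to\infty\,.
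\end{equation}

The examples built on these models are very orderly. For $3\le d\le6$ there is a self-similar blow-up which is stable among equivariant maps \cite{bds,aks} and survives perturbations of the target \cite{wit}. For $d=2$ and $d\ge7$ the type~II solutions of \cite{rs,bs,gin} have discrete families of rates, given by powers of $1-t$ up to logarithms. In all these cases the singularity is a point, and in \cite{dppw} it is a circle.

\begin{rem}
The general theory says much less. The blow-up set is closed and has finite $(d-2)$-dimensional Hausdorff measure \cite{s,cheng}, and there are stratification and rectifiability theorems \cite{chn,fwwz}. In the type~I case the blow-up limits are smooth shrinkers, which are constant in dimensions one and two, so dimension reduction bounds the dimension of the blow-up set by $d-3$ (see \cite{lw}). These results give no upper bound for the rate.
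\end{rem}

We show that for smooth targets there is no such bound, and that inside a subtorus of the largest allowed dimension the blow-up set is subject to no condition except being closed. Let $h_0$ be the product of the round and the Euclidean metric on
\[
 N=S^d\times\R^{2d+1}\,.
\]
For $h_0$ the flow splits into Eq.\eqref{sphere} and the linear heat equation. We denote by $u$ the $S^d$-component of a map $U$ into $N$.

\begin{theorem}\label{main}
Let $d\ge2$. There are smooth metrics $h$ on $N$, arbitrarily close to $h_0$ in $C^\infty$ and equal to $h_0$ outside a compact set, with the following property. Let $2\le m\le d$ and let $K\subset\T^{d-m}$ be any nonempty compact set.
\begin{itemize}
\item[(I)] If $3\le m\le 6$, then Eq.\eqref{flow} has a smooth solution $U:[0,1)\times\T^d\to(N,h)$ whose blow-up set is $\{0\}\times K$ and whose blow-up is of type~I.
\item[(II)] For every continuous $\omega:[0,1)\to(0,\infty)$, Eq.\eqref{flow} has a smooth solution $U:[0,1)\times\T^d\to(N,h)$ whose blow-up set is $\{0\}\times K$ and which satisfies
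\[
 \min_{z\in K}|\nabla U(t,0,z)|\ge\omega(t)\qquad\text{for all $t$ close to $1$}\,.
\]
\end{itemize}
Moreover, for $z\in K$ the maps $y\mapsto u(t,\lambda y,z)$ converge locally uniformly, as $t\to1$, to the map \eqref{ansatz} with $v=q(r)$. Here $q=f$ and $\lambda=\sqrt{1-t}$ in case {\rm(I)}, while $q=Q$ and $0<\lambda(t,z)\le1/\omega(t)$ in case {\rm(II)}.
\end{theorem}

The metric does not depend on $K$ or $\omega$; only the initial data do. Since $h-h_0$ has compact support, $\R^{2d+1}$ may be replaced by a large flat torus, which makes the target closed. For example, $K$ can be a Cantor set of any dimension up to $d-m$, or of positive $(d-m)$-dimensional measure.

The idea of prescribing a singular set by means of a smooth, non-analytic metric is due to Simon \cite{simon}, who treated stable minimal hypersurfaces. Tsiamis \cite{ts} carried it over to the mean curvature flow. In both works the metric is made for a given set. The closest result for harmonic maps is that of Jiang, Li and Yu \cite{jly}, who disproved the codimension three conjecture by constructing stationary harmonic maps with singular sets of dimension $d-2$. Those maps are static solutions of Eq.\eqref{flow}, singular from the outset. Non-analytic targets were used earlier by White \cite{white} and Topping \cite{top} to produce non-unique tangent maps and bubbles. Designing a system around a prescribed evolution is also the method of Tao \cite{tao}.

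The proof has three parts. We first solve Eq.\eqref{sphere}, with a prescribed concentration scale, up to an error which is smooth across the singular set. We then cancel this error by a change of the target metric, using the flat factor to record the position, the time and one parameter. Finally we encode all the choices of $K$ and $\omega$ in that parameter.

Fix $m$, and let $\zeta=(t,z,\epsilon)$ range over $D=[0,1]\times\T^{d-m}\times[0,1]$. Here $\epsilon$ is the parameter, and $\nabla$, $\Delta$ refer to $x=(y,z)$ only. Let $\delta\ge0$ be a smooth function on $D$. Put $\mu=e^{-1/\delta}$, with $\mu=0$ where $\delta=0$. We consider two cases:
\begin{itemize}
\item[(I)] $3\le m\le6$, $\delta$ is independent of $t$, $\lambda=\sqrt{1-t+\mu}$ and $q=f$;
\item[(II)] $m\ge2$, $\lambda=\mu$ and $q=Q$.
\end{itemize}
Set
\[
 \sigma=\sqrt{r^2+\lambda^2}\,,\qquad \Sigma=\{(y,\zeta):\ y=0,\ \lambda(\zeta)=0\}\,.
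\]
Let $u_0$ be the map \eqref{ansatz} with $v=q(r/\lambda)$, which means $v=q(\infty)$ where $\lambda=0$.

\begin{lemma}\label{approx}
In either case there is a smooth map $u:(\T^m\times D)\setminus\Sigma\to S^m$ such that the functions
\begin{equation}\label{psi}
 \psi=u_t-\Delta u-|\nabla u|^2u\,,\qquad F_\alpha=\langle\psi,\partial_\alpha u\rangle\quad(\alpha=x^1,\dots,x^d,t,\epsilon)
\end{equation}
extend smoothly to $\T^m\times D$. For $r\le1$,
\begin{equation}\label{bounds}
\begin{aligned}
 |u-u_0|&\le C\sigma^{3/2}\,,\qquad & |\nabla_y(u-u_0)|&\le C\sigma^{1/2}\,,\\
 |\nabla_y u|&\le C\sigma^{-1}\,, & |\nabla_z u|&\le C\sigma^{-1/2}\,.
\end{aligned}
\end{equation}
In case {\rm(II)} also $|u_t|\le C\sigma^{-1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: setting.} Write $v=r\varphi$ and, for the moment, regard $\varphi$ as a radial function of $y\in\R^{m+2}$. Eq.\eqref{eqv} takes the form $\cE(\varphi)=0$, where
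\[
 \cE(\varphi)=\varphi_t-\Delta_z\varphi-\Delta_y\varphi+G(y,\varphi)\,,\qquad
 G(y,\varphi)=\frac{m-1}{r^3}\Big(\frac12\sin2r\varphi-r\varphi\Big)\,.
\]
The function $G$ is smooth, and its derivatives $G_k=\partial_\varphi^kG$ satisfy
\begin{equation}\label{hom}
 G_k(y,\varphi)=a^{k-3}G_k(y/a,a\varphi)\qquad(a>0)\,.
\end{equation}
Split $\cE=\cE_0+P$, with $P=-\Delta_z$ in case (I) and $P=\partial_t-\Delta_z$ in case (II). Then $\varphi_0=q(r/\lambda)/r$ solves $\cE_0(\varphi_0)=0$. Let $\cH$ be the linearization of $\cE_0$ at $\varphi_0$.

Let $\cO^a$ be the space of smooth functions $w$ on $(\{r\le2\}\times D)\setminus\Sigma$ such that
\[
 |\partial_y^\beta\partial_\zeta^\gamma w|\le C_{\beta\gamma}\,\sigma^{a-|\beta|-2|\gamma|}\qquad\text{for all }\beta,\gamma\,.
\]
We have $\cO^a\cO^b\subset\cO^{a+b}$, and a smooth function of elements of $\cO^0$ lies in $\cO^0$. Since $\lambda^2$ is smooth, $\sigma^a\in\cO^a$. Taking $a=\sigma$ in \eqref{hom}, we see that
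\begin{equation}\label{Gk}
 G_k(y,w)\in\cO^{k-3}\qquad\text{for }w\in\cO^{-1}\,.
\end{equation}
All derivatives of an element of $\cO^\infty=\bigcap_a\cO^a$ tend to zero at $\Sigma$, so its extension by zero is smooth.

In Steps 3 and 4 we construct vector spaces $\cV_j$, $j\ge0$, of functions radial in $y$, with the following properties.
\begin{itemize}
\item[(a)] $\varphi_0\in\cO^{-1}$ and $\cV_j\subset\cO^{2j-3/2}$.
\item[(b)] The derivatives $\partial_z$, and in case (II) also $\partial_t$, map $\varphi_0$ into $\cV_0$ and each $\cV_j$ into itself.
\item[(c)] $G_k(y,\varphi_0)\cV_{j_1}\cdots\cV_{j_k}\subset\cV_{j_1+\dots+j_k-1}$ for $k\ge2$ and $j_i\ge1$.
\item[(d)] For $j\ge1$, every element of $\cV_{j-1}$ equals $\cH w$ for some $w\in\cV_j$.
\end{itemize}

\emph{Step 2: proof of the lemma, assuming {\rm(a)--(d)}.} We define $\varphi_j\in\cV_j$, $j\ge1$, inductively. The coefficient of $\theta^j$ in the Taylor expansion of $G(y,\sum_i\theta^i\varphi_i)$ has the form $G_1(y,\varphi_0)\varphi_j+N_j$. Here $N_j$ involves only $\varphi_0,\dots,\varphi_{j-1}$ and belongs to $\cV_{j-1}$ by (c). By (b) and (d) we can choose $\varphi_j\in\cV_j$ with
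\[
 \cH\varphi_j=-P\varphi_{j-1}-N_j\,.
\]
For $\varphi^J=\varphi_0+\dots+\varphi_J$ this gives
\[
 \cE(\varphi^J)=P\varphi_J+\int_0^1\frac{(1-\theta)^J}{J!}\,\partial_\theta^{J+1}G\Big(y,\sum_{i\le J}\theta^i\varphi_i\Big)d\theta\,.
\]
The integrand is a combination of terms $G_k\varphi_{j_1}\cdots\varphi_{j_k}$ with $j_i\geq 1$ and $\sum j_i\ge J+1$. By (a), $\varphi_j\in\cO^{j-1}$. So by \eqref{Gk} each term lies in $\cO^{J-2}$, uniformly in $\theta$. Also $P\varphi_J\in\cV_J$. Therefore $\cE(\varphi^J)\in\cO^{J-2}$ for $J\geq1$.

We now sum the series by Borel's method. Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The functions $\chi(\sigma/a)$, $0<a\le1/2$, are bounded in $\cO^0$. Choose $a_j\downarrow0$ so fast that the derivatives of $\chi(\sigma/a_j)\varphi_j$ of order at most $j$ obey the bounds defining $\cO^{2j-2}$ with the constant $2^{-j}$. This is possible by (a). The sum
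\[
 \varphi=\varphi_0+\sum_{j\ge1}\chi(\sigma/a_j)\varphi_j
\]
is locally finite off $\Sigma$, and $\varphi-\varphi^J\in\cO^{2J+1/2}$ for every $J\ge0$. Hence $\cE(\varphi)-\cE(\varphi^J)\in\cO^{2J-7/2}$. As $J$ is arbitrary, $\cE(\varphi)\in\cO^\infty$.

Return to $y\in\R^m$ and let $u$ be the map \eqref{ansatz} with $v=\chi(r)r\varphi$. It is constant for $r\ge2$, so it is defined for $y\in\T^m$. For $r\le1$ it is a smooth function of $y\varphi\in\cO^0$, and
\[
 \psi=\cE(\varphi)\,\big(y\cos r\varphi,\,-r\sin r\varphi\big)\,.
\]
Thus $\psi$ and $F_\alpha$ belong to $\cO^\infty$ and extend smoothly. The first three bounds in \eqref{bounds} follow from $\varphi_0\in\cO^{-1}$ and $\varphi-\varphi_0\in\cO^{1/2}$. Together with (a) and (b), the latter gives $\partial_z\varphi\in\cO^{-3/2}$, and in case (II) also $\partial_t\varphi\in\cO^{-3/2}$. This proves the remaining bounds.

\emph{Step 3: the spaces $\cV_j$ in case {\rm(II)}.} Let $\cA$ be the algebra of functions on $\{\delta>0\}$ of the form $\delta^{-n}c$, with $n\ge0$ and $c$ smooth on $D$. It is closed under differentiation and contains $\partial_\zeta\mu/\mu$. Its elements are $O(\mu^{-\eta})$ for every $\eta>0$.

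Write $\xi=y/\lambda$, $\rho=|\xi|$ and $\langle\xi\rangle=\sqrt{1+\rho^2}=\sigma/\lambda$. Let $\cS^a$ be the space of smooth radial functions on $\R^{m+2}$ with $\partial^\beta Y=O(\langle\xi\rangle^{a-|\beta|})$ for all $\beta$. Define $\cV_j$ as the span of the functions
\[
 w=c(\zeta)\,\lambda^{2j-1}\,Y(y/\lambda)\,,\qquad c\in\cA\,,\quad Y\in\cS^{2j-4/3}\,,
\]
extended by zero where $\lambda=0$. Since $\xi\cdot\nabla$ preserves $\cS^a$, all the derivatives $\partial_\zeta$ preserve $\cV_j$. Consequently
\begin{equation}\label{est2}
 |\partial_y^\beta\partial_\zeta^\gamma w|\le C\delta^{-n}\lambda^{1/3}\sigma^{2j-4/3-|\beta|}\le C\lambda^{1/4}\sigma^{2j-4/3-|\beta|}\,.
\end{equation}
The factor $\lambda^{1/4}$ shows that $w$ is smooth across $\{\lambda=0,\ r>0\}$, and so $w\in\cO^{2j-3/2}$.

By \eqref{Qtail}, the function $\varphi_0-Q(\infty)/r$ is smooth across the same set. Moreover $\varphi_0=\lambda^{-1}\phi(\xi)$ with $\phi=Q(\rho)/\rho\in\cS^{-1}$, and
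\[
 \partial_\zeta\varphi_0=-\frac{\partial_\zeta\lambda}{\lambda}\,\lambda^{-1}Q'(\rho)\in\cV_0\,,
\]
because $Q'\in\cS^{-4/3}$. This proves (a) and (b).

By \eqref{hom}, $G_k(y,\varphi_0)=\lambda^{k-3}G_k(\xi,\phi)$. For $\rho\ge1$ the last factor is $\rho^{k-3}$ times a smooth function of $Q$, so it lies in $\cS^{k-3}$. With $j=\sum j_i$, a product as in (c) therefore carries the power $\lambda^{2j-3}$, and its profile has order $2j-3-k/3\le2(j-1)-4/3$. This proves (c).

For (d) we must solve $-\Delta Y+G_1(\xi,\phi)Y=B$ with $Y\in\cS^{a+2}$, given $B\in\cS^a$ and $a=2j-10/3>-2$. Take the smooth radial solution with $Y(0)=0$. With a dot denoting $\rho\partial_\rho$, it satisfies
\[
 \ddot Y+m\dot Y+(m-1)(1-\cos2Q)\,Y=-\rho^2B\,.
\]
As $\rho\to\infty$ the coefficient of $Y$ tends to $0$ if $m=2$, and to $2(m-1)$ if $m\ge3$. In both cases the limiting characteristic exponents have real parts at most $0$. So the propagator from $\rho'$ to $\rho\ge\rho'\ge1$ is $O((\rho/\rho')^\eta)$ for every $\eta>0$. Taking $\eta<a+2$ in Duhamel's formula, we get $|Y|+|\dot Y|=O(\rho^{a+2})$. The higher derivatives are estimated by differentiating the equation.

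\emph{Step 4: the spaces $\cV_j$ in case {\rm(I)}.} Put $s=\lambda^2=1-t+\mu$, so that $\mu\le s\le\sigma^2$. Call a function of $(y,s)$ \emph{homogeneous of degree $b$} if it is smooth on $\{s\ge0\}\setminus\{(0,0)\}$, radial in $y$, and satisfies $W(ay,a^2s)=a^bW(y,s)$ for $a>0$. For $r>0$ the function $f(r/\sqrt s)$ is a bounded solution of a semilinear heat equation in the time $-s$. By interior estimates it is smooth up to $s=0$. Hence $\varphi_0$ is homogeneous of degree $-1$, and in particular $\varphi_0\in\cO^{-1}$.

Let $\cW^b$ be the space of polynomials in $\log\sigma$ whose coefficients are homogeneous of degree $b$. Let $\cA$ be as in Step 3, with $c$ independent of $t$. Define $\cV_j$ as the span of the functions
\[
 w=c(z,\epsilon)\,\mu^{l}\,W(y,s)\,,\qquad c\in\cA\,,\quad l\in\{1,2,\dots\}\,,\quad W\in\cW^{2j-1-2l}\,.
\]
The factor $c\mu^l$ extends smoothly by zero and is $O(\mu^{l-1/8})=O(\sigma^{2l-1/4})$. Thus $w$ is smooth off $\Sigma$ and $w=O(\sigma^{2j-3/2})$. A derivative in $y$ costs a factor $\sigma^{-1}$, and a derivative in $t$ costs $\sigma^{-2}$. A derivative in $z$ or $\epsilon$ either falls on $c\mu^l$, or replaces $W$ by an element of $\cA$ times $\mu\,\partial_sW$. It therefore preserves $\cV_j$ and maps $\varphi_0$ into $\cV_0$. This proves (a) and (b). Property (c) holds because $G_k(y,\varphi_0)$ is homogeneous of degree $k-3$.

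For (d) it suffices to show that
\[
 \cH=-\partial_s-\Delta_y+G_1(y,\varphi_0)
\]
maps $\cW^b$ onto $\cW^{b-2}$ for every $b$. With $\xi=y/\sqrt s$ and $\rho=|\xi|$ we have
\[
 \cH\big(s^{b/2}Y(\xi)\big)=s^{b/2-1}\Big(L-\frac b2\Big)Y\,,
\]
where
\[
 L=-\Delta+\frac12\,\xi\cdot\nabla+(m-1)\frac{\cos2f-1}{\rho^2}\,.
\]
The operator $L$ is self-adjoint with compact resolvent on the radial functions in $L^2(\R^{m+2},e^{-\rho^2/4}d\xi)$. Its eigenvalues are simple, since a regular radial solution is determined by its value at the origin.

Let $B=s^{b/2-1}\tilde B(\xi)$ be homogeneous of degree $b-2$, so that $\tilde B=O(\langle\xi\rangle^{b-2})$. We claim that if $Y$ lies in the domain of $L$ and $(L-b/2)Y=\tilde B$, then $W=s^{b/2}Y(\xi)$ is homogeneous of degree $b$. Only the smoothness at $s=0$ needs proof. The function $Z=2\rho^b-\rho^{b-1}$ satisfies
\[
 \Big(L-\frac b2\Big)Z=\frac12\rho^{b-1}+O(\rho^{b-2})\,.
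\]
For large $R$, the quadratic form of $L-b/2$ is positive on functions supported in $\{\rho\ge R\}$. Testing with $(\pm Y-CZ)_+$ on this region, with $C$ large, gives $|Y|\le CZ$ there. So $W$ is bounded near every point with $s=0$ and $r>0$. Interior estimates for $\cH W=B$ then prove the claim.

We now solve $\cH W=(\log\sigma)^kB$ by induction on $k\geq0$. It is enough to do so modulo lower powers of $\log\sigma$, which are absent when $k=0$. If $b/2$ is not an eigenvalue of $L$, the claim gives a homogeneous $W_1$ with $\cH W_1=B$, and we take $W=(\log\sigma)^kW_1$.

Otherwise let $Y_*$ be the eigenfunction. By the claim, $W_*=s^{b/2}Y_*(\xi)$ is homogeneous of degree $b$. Since $\cH W_*=0$, the function $B_*=\cH(W_*\log\sigma)$ is homogeneous of degree $b-2$. From $\log\sigma=\frac12\log s+\log\langle\xi\rangle$ we find
\[
 \tilde B_*=-\frac12Y_*+\Big(L-\frac b2\Big)\big(Y_*\log\langle\xi\rangle\big)\,,\qquad
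 \langle\tilde B_*,Y_*\rangle=-\frac12\|Y_*\|^2\ne0\,.
\]
So there is a constant $c_*$ for which $\tilde B-c_*\tilde B_*$ is orthogonal to $Y_*$. The claim then gives a homogeneous $W_1$ with $\cH W_1=B-c_*B_*$, and we take
\[
 W=(\log\sigma)^kW_1+\frac{c_*}{k+1}(\log\sigma)^{k+1}W_*\,.
\]
This proves (d) and completes the proof of the lemma.
\end{proof}

Next we remove the error. Let $I\subset\R$ be a finite union of disjoint compact intervals, and let $X=(x,t,\epsilon)$ range over $M=\T^d\times[0,1]\times I$. The map
\[
 \Phi(X)=\big(e^{-t+ix^1},\dots,e^{-t+ix^d},\epsilon\big)\in\mathbb{C}^d\times\R=\R^{2d+1}
\]
is an embedding of $\T^d\times\R^2$ and satisfies $\Phi_t=\Delta\Phi$.

\begin{lemma}\label{metric}
Let $\Sigma\subset M$ be closed, and let $u:M\setminus\Sigma\to S^d$ be a smooth map for which the functions \eqref{psi} extend smoothly to $M$. For all large $A$ there is a smooth metric $h_A$ on $N$ such that $U=(u,A\Phi)$ solves Eq.\eqref{flow} off $\Sigma$ for every $\epsilon\in I$. The tensor $h_A-h_0$ has compact support and tends to zero with all derivatives, uniformly, as $A\to\infty$. Moreover,
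\begin{equation}\label{grad}
 |\nabla U|_{h_A}^2=|\nabla u|^2+dA^2e^{-2t}\,.
\end{equation}
\end{lemma}

\begin{proof}
Repeated indices are summed, and $i,j$ refer to the variables $x$. For any symmetric two-tensor $k$ on a target, consider the one-form along $U$ given in local coordinates by
\[
 \cT_k(U)_a=k_{ab}(U)\,U^b_t-\partial_i\big(k_{ab}(U)\,\partial_iU^b\big)+\frac12(\partial_ak_{bc})(U)\,\partial_iU^b\partial_iU^c\,.
\]
It is the sum of $k(U_t,\cdot)$ and the first variation of $\frac12\int k(\partial_iU,\partial_iU)\,dx$. Hence it is linear in $k$, and $\cT_{\pi^*k}(U)=\pi^*\cT_k(\pi\circ U)$ for every smooth map $\pi$. For a metric $h$, Eq.\eqref{flow} says that $\cT_h(U)=0$. If $p\in S^d\subset\R^{d+1}$ is the variable on the sphere, then
\begin{equation}\label{T0}
 \cT_{h_0}(u,A\Phi)=\langle\psi,dp\rangle\,.
\end{equation}

On $S^d\times M$ define the smooth tensor
\[
 \kappa=-\frac2d\,\langle\psi(X),p\rangle\,|dx|^2-2\,dt\,\big(F_i\,dx^i+F_\epsilon\,d\epsilon\big)-\big(F_t+\partial_iF_i\big)\,dt^2\,,
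\]
and let $\Gamma(X)=(u(X),X)$. The part of $\cT_\kappa(\Gamma)$ along the sphere is $\frac12d_p\kappa_{ii}=-\langle\psi,dp\rangle$. Since $\langle\psi,u\rangle=0$, we have $\kappa_{ij}\circ\Gamma=0$ and
\[
 \frac12(\partial_\alpha\kappa_{ii})\circ\Gamma=-\langle\partial_\alpha\psi,u\rangle=F_\alpha\,.
\]
Thus the component of $\cT_\kappa(\Gamma)$ along $dX^\alpha$ is
\[
 \kappa_{\alpha t}-\partial_i(\kappa_{\alpha i}\circ\Gamma)+F_\alpha\,.
\]
For $\alpha=x^j$ and $\alpha=\epsilon$ this is $-F_\alpha+F_\alpha=0$. For $\alpha=t$ it is $-F_t-\partial_iF_i+\partial_iF_i+F_t=0$. Therefore
\begin{equation}\label{Tk}
 \cT_\kappa(\Gamma)=-\langle\psi,dp\rangle\,.
\end{equation}

Extend the coefficients of $\kappa$ smoothly to all $(t,\epsilon)\in\R^2$. Let $\pi$ be a smooth map from a tubular neighborhood of the image of $\Phi$ to $\T^d\times\R^2$, with $\pi\circ\Phi=\mathrm{id}$. Multiply $(\mathrm{id}\times\pi)^*\kappa$ by a cutoff which has compact support in that neighborhood and equals $1$ near $\Phi(M)$. The result is a compactly supported tensor $k=k_{ab}(p,w)\,dw^adw^b$ on $N$, where $w\in\R^{2d+1}$. Put
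\[
 h_A=h_0+A^{-2}k_{ab}(p,w/A)\,dw^adw^b\,.
\]
This tends to $h_0$ as stated, so it is a metric for large $A$. Its second term is the pull-back of $k$ by $(p,w)\mapsto(p,w/A)$. Hence \eqref{T0} and \eqref{Tk} give $\cT_{h_A}(u,A\Phi)=0$. Finally, \eqref{grad} follows from $\kappa_{ij}\circ\Gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use two classical facts. Every nonempty compact metric space is a continuous image of the Cantor set $\cC\subset[0,1]$. Every closed subset of $D$ is the zero set of a nonnegative smooth function.

Fix $m$. The nonempty compact subsets of $\T^{d-m}$ form a compact space $\mathcal K$ in the Hausdorff metric. Choose a continuous surjection
\[
 \cC\to\mathcal K\times[0,1]^{\mathbb N}\,,\qquad \epsilon\mapsto\big(K(\epsilon),b_1(\epsilon),b_2(\epsilon),\dots\big)\,.
\]
Then $\Lambda=\{(z,\epsilon):\epsilon\in\cC,\ z\in K(\epsilon)\}$ is compact. In case (I), let $\delta(z,\epsilon)$ vanish exactly on $\Lambda$. In case (II), put $T_j=[1-2^{-j},1-2^{-j-1}]$ for $j\geq1$, and let $\delta$ vanish exactly on
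\[
 (\{1\}\times\Lambda)\ \cup\ \bigcup_{j\ge1}\big\{(t,z,\epsilon)\in T_j\times\Lambda:\ b_j(\epsilon)=0\big\}\,.
\]
This set is closed because the intervals $T_j$ accumulate only at $1$.

Apply Lemma~\ref{approx} for each $m$ and each admissible case. We obtain finitely many families of maps into $S^d$. Translate their parameter intervals so that they become disjoint, and apply Lemma~\ref{metric} to their union. This defines $h=h_A$, with $A$ as large as we like. It remains to choose $\epsilon$.

In case (I), take $\epsilon$ with $K(\epsilon)=K$. Then $\lambda$ vanishes exactly when $t=1$ and $z\in K$. By \eqref{bounds} and \eqref{grad}, $|\nabla U|\le C/\sqrt{1-t}$, so the blow-up is of type~I. For $z\in K$ we have $\lambda=\sqrt{1-t}$.

In case (II) we may assume that $\omega(t)\ge1/(1-t)$. On the compact set $T_j\times\Lambda$, the continuous function $\lambda$ vanishes wherever $b_j(\epsilon)=0$. Hence there is $\beta_j\in(0,1]$ such that $\lambda\le1/\max_{T_j}\omega$ at all points of $T_j\times\Lambda$ with $b_j(\epsilon)\le\beta_j$. Take $\epsilon$ with $K(\epsilon)=K$ and $b_j(\epsilon)=\beta_j$ for all $j$. As no $b_j(\epsilon)$ is zero, $\lambda$ again vanishes exactly when $t=1$ and $z\in K$. Furthermore $\lambda(t,z)\le1/\omega(t)$ for $z\in K$ and $1/2\le t<1$.

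In both cases $U$ is smooth on $[0,1]\times\T^d$ except at the points $(1,0,z)$ with $z\in K$. By \eqref{bounds} and \eqref{grad},
\[
 |\nabla U(t,0,z)|\ge\frac{\sqrt m\,q'(0)}{\lambda}-C\lambda^{1/2}\,.
\]
So the blow-up set is $\{0\}\times K$. In case (II) the right side exceeds $1/\lambda\ge\omega(t)$ for $z\in K$ and $t$ close to $1$, since $Q'(0)=1$ and $m\geq2$. The convergence of the rescaled maps follows from $|u-u_0|\le C\sigma^{3/2}$.
\end{proof}

Some comments on the result follow.

\begin{rem}
The spheres $S^d\times\{w\}$ are round for the metric $h$, and the blow-up profiles in Theorem~\ref{main} solve the unperturbed equation \eqref{eqv}. By the theorem of Bizo\'n and Wasserman, there is no such profile in case (I) for $m\ge7$. Case (II) has no dimensional threshold. There $\lambda$ vanishes to infinite order, so for $m\ge3$ the parabolic rescalings about a singular point converge, away from $y=0$, to the equator map $(y/r,0)$. In particular, for $m=d\in\{3,4,5,6\}$ we get an isolated type~II singularity modeled on the equator map, although this map is unstable. For radial solutions of the semilinear heat equation the corresponding behavior was excluded by Matano and Merle \cite{mm}.
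\end{rem}

\begin{rem}
The construction does not have to stop at the first singular time. For weak solutions into spheres which satisfy the local energy inequality and the stationarity identity, the singular set has zero $d$-dimensional parabolic Hausdorff measure \cite{fel,cll}. The static maps of \cite{jly} indicate that one cannot expect more for general smooth metrics. The next theorem shows that nothing is gained by starting from smooth data, or by admitting only strong limits of smooth solutions. On $\R\times\T^{d-2}$, the measure in question is a multiple of Lebesgue measure.

\begin{theorem}\label{weak}
The metric $h$ in Theorem~\ref{main} can be chosen with the following additional property. For every compact set $K\subset(0,1)\times\T^{d-2}$ of Lebesgue measure zero, there is a weak solution $U$ of Eq.\eqref{flow} on $[0,1]\times\T^d$ whose singular set is exactly $\{(t,0,z):(t,z)\in K\}$. It is the strong limit in $H^1((0,1)\times\T^d)$ of smooth solutions whose initial data converge in $C^\infty$.
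\end{theorem}

\begin{proof}
Choose a continuous surjection $\epsilon\mapsto K(\epsilon)$ from $\cC$ onto the space of nonempty compact subsets of $[0,1]\times\T^{d-2}$. Let $\delta$ vanish exactly on $\{(t,z,\epsilon):\epsilon\in\cC,\ (t,z)\in K(\epsilon)\}$. Add the family given by Lemma~\ref{approx}, in case (II) with $m=2$, to those used above.

If $K$ is empty, take any $\epsilon\notin\cC$. Otherwise take $\epsilon$ with $K(\epsilon)=K$, and a sequence $\epsilon_n\to\epsilon$ in $[0,1]\setminus\cC$. The corresponding solutions $U_n$ are smooth. They converge to $U$ smoothly away from the stated set, and in particular at $t=0$.

The energy of $u_0$ on a plane $\{(t,z)=\mathrm{const}\}$ is at most $8\pi$. By Lemma~\ref{approx}, the integrals
\[
 \int_{\T^2}\big(|\nabla U_n|^2+|\partial_tU_n|^2\big)\,dy
\]
are therefore bounded uniformly in $n$, $t$ and $z$. On every slice with $(t,z)\notin K$ the convergence is smooth, and $K$ is a null set. Dominated convergence in $(t,z)$ gives $U_n\to U$ in $H^1$. Hence $U$ is a weak solution.

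Every point of $K$ is a limit of points $(t,z)$ at which $\lambda$ is positive and tends to zero. On the disc $r\le\lambda$ over such a point, the oscillation of $u$ is bounded below, by \eqref{bounds}. So $U$ is essentially discontinuous at every point of the stated set.
\end{proof}

By the strong convergence, $U$ satisfies the stationarity identity and the local energy \emph{equality} in the sense of distributions. Its singular set can nevertheless have parabolic dimension $d$.
\end{rem}

\begin{rem}
Our metrics are not real analytic, and the proof uses functions vanishing to infinite order in an essential way. We make no claim about the round sphere itself or about generic initial data. The theorems do show that a general upper bound on the blow-up rate, or a structure theorem excluding such blow-up sets, must use a property of the target which is destroyed by arbitrarily small smooth perturbations of $h_0$. We do not know whether real analyticity is enough.
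\end{rem}

\end{document}
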